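\documentclass{amsart}
\usepackage{amssymb}

\def\nin{\noindent}
\def\h{\hbar}
\def\p{\partial}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\renewcommand{\l}{\lambda}

\begin{document}

\title{Quantum connections of symplectic resolutions are rational}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $X$ be any conical symplectic resolution. We prove that the operator which
shifts the equivariant parameter of its quantum connection from $kz$ to $0$,
for an integer $k>0$, is a Laurent polynomial in the Novikov variables
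(Theorem $1$). Consequently, quantum multiplication by divisors on $X$ is a
rational function. Previously this was known in families of examples, where
the quantum product had been computed. The proof is a dimension count on the
twistor deformation of $X$.

Using the Kawasaki -- Riemann -- Roch formula, we then show that the poles are
simple and that the residues are semisimple Lagrangian correspondences
(Theorem $2$). The finite multiple cover formula conjectured by Okounkov follows
whenever $X$ has a symplectic torus action with finitely many fixed points, or
its cohomology is generated by divisors. For other $X$ one part of that
conjecture remains open, namely that all poles lie at roots of unity.
\end{abstract}

\maketitle

\nin {\bf Introduction.} The twisted Gromov -- Witten theory of Coates and
Givental \cite{CG} gives the following J-function for $T^*\CC P^n$:
\begin{equation} \label{J}
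J= z\, e^{P\ln Q/z}\sum_{d\geq 0} Q^d\,
\frac{\prod_{j=0}^{d-1}(\l-P-jz)^{n+1}}{\prod_{j=1}^{d}(P+jz)^{n+1}},
\qquad P^{n+1}=0 .
\end{equation}
Here $\l$ is the weight of the scalar action on the fibers. Put $\l=kz$ with
$k$ a positive integer. Then the factor with $j=k$ vanishes, and the series
stops at $d=k$. We will show that this termination has a geometric cause, which
persists when no hypergeometric formula is available.

A basic prediction of mirror symmetry is that the quantum connection of a
Calabi -- Yau manifold, defined by an infinite series of curve counts, is an
algebraic differential equation. The quantum Lefschetz theorem of \cite{CG}
and its Serre-dual version confirm this in many cases by producing the
solutions. They need a presentation of the manifold as a complete intersection
in, or a bundle over, a space whose invariants are known. We prove the
prediction, with no presentation at hand, for all conical symplectic
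resolutions.

For these spaces Braverman, Maulik and Okounkov \cite{BMO} showed that the
quantum corrections to multiplication by a divisor $D$ are Lagrangian
correspondences. Okounkov \cite{Ok} conjectured that they add up to a
{\em finite} sum
\begin{equation} \label{conj}
D\bullet\ =\ D+\h\sum_{\b} (D\cdot\b)\,\frac{Q^{\b}}{1-Q^{\b}}\,N_{\b},
\end{equation}
where $\h$ is the weight of the symplectic form. (The signs sometimes put in
front of $Q^{\b}$ can be absorbed by adding terms of degree $2\b$.) This is
known for Hilbert schemes of points on $\CC^2$ and on $A_n$-resolutions
\cite{OP1, MOb}, cotangent bundles of flag varieties \cite{BMO, Su}, hypertoric
varieties \cite{MS}, Nakajima varieties \cite{MO}, and resolved slices in
simply-laced affine Grassmannians \cite{Da}. Each proof computes the answer from
the special structure of the family. To our knowledge, rationality was not known
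in general.

Theorem $1$ is the termination property for an arbitrary conical symplectic
resolution. It implies at once that $D\bullet$ is rational (Corollary $1$).
Theorem $2$ describes the poles, and Corollary $2$ proves (\ref{conj}) under
either of the two hypotheses named in the abstract.

We use the shift operators of Seidel \cite{Se} in the equivariant form
developed in \cite{OP2, BMO, MO, Ir}. The use of deformations of $X$ comes from
\cite{OP1, BMO}. The new step is to make the sections counted by a shift
operator unobstructed, by regluing the fibration where its fibers are affine.
After that, semismallness leaves no room for a contribution of bubbles.

\bigskip

\nin {\bf 1. Symplectic resolutions.} A {\em conical symplectic resolution} is a
smooth connected complex variety $X$ of dimension $2n$, with an algebraic
symplectic form and an action of $T=\CC^{\times}$, such that
\begin{itemize}
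\item the map $\pi: X\to \bar X:=\Spec\CC[X]$ is projective and birational;
\item the weights of $T$ on $\CC[X]$ are non-negative, and only the constants
have weight $0$;
\item the symplectic form has weight $\ell>0$.
\end{itemize}
Cohomology has rational coefficients. We write $H^*_T(pt)=\QQ[\l]$ and
$\h=\ell\l$. Degrees $\b$ of curves are taken in $H_2(X;\ZZ)$ modulo torsion. All
other homology groups are those of Borel and Moore. We need the following known
facts.

\smallskip

(a) The map $\pi$ is semismall, that is, $Z=X\times_{\bar X}X$ has dimension
$2n$ \cite{Ka1}. The odd cohomology of $X$ vanishes, and $H^2(X)$ is spanned by
divisors \cite{BPW}.

(b) An ample class determines the {\em twistor deformation} $p:Y\to\CC$ of $X$
\cite{Ka2, BPW}. It is a smooth $T$-equivariant family of symplectic varieties
$Y_c$ with $Y_0=X$, and $p$ has weight $\ell$. The map
$Y\to\bar Y:=\Spec\CC[Y]$ is projective. It restricts to $\pi$ over $c=0$ and is an
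isomorphism over $c\neq 0$. The action of $T$ contracts $\bar Y$ to a point.

(c) The restriction $H^*(Y)\to H^*(Y_c)$ is an isomorphism for every $c$
\cite[Section 1.3]{HR}.

(d) The convolution algebra $H_{4n}(Z)$ is semisimple \cite[Section 8.9]{ChG}.

\smallskip

Let $\A$ be the image of $H_{4n}(Z)$ in $\operatorname{End}H^*(X)$. Then $\A$ also
acts on the equivariant cohomology of $X$ with respect to any torus. Indeed, the
kernel of $H_{4n}(Z)\to\A$ is generated by an idempotent, and an idempotent on a
free graded module is zero if it vanishes modulo the equivariant parameters.

Let $\b\neq 0$. The moduli space $Y_{0,2,\b}$ of two-pointed genus $0$ stable
maps to $Y$ has virtual dimension $2n$. All the curves lie in fibers of $\pi$, so
we can put
\[ L_{\b}=(\ev_1\times\ev_2)_*[Y_{0,2,\b}]\in H_{4n}(Z). \]
Square brackets denote virtual classes. The class $[X_{0,2,\b}]$ is the Gysin
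restriction of $[Y_{0,2,\b}]$ to $p=0$, and so equals $\h\,[Y_{0,2,\b}]$. Quantum
multiplication by a divisor class is therefore
\begin{equation} \label{prod}
D\bullet_{\l}\ =\ D+\h\sum_{\b\neq 0}(D\cdot\b)\,Q^{\b}L_{\b}.
\end{equation}
Here and below $D$ is lifted to $H^2_T(X)$ so as to vanish at a chosen fixed
point. We have $L_{\b}1=0$. Moreover, $L_{\b}=0$ unless $\b$ is a multiple of one
of finitely many primitive classes $\a$. These are the classes for which
$\a^{\perp}\subset H^2(X;\CC)$ lies in the discriminant of the universal
deformation of $X$. See \cite{BMO, Ok} for these statements and \cite{Na} for the
deformation.

\bigskip

\nin {\bf 2. Shift operators.} Let $t$ and $u=1/t$ be coordinates on $\CC P^1$.
For $k\in\ZZ$, define a bundle $P_k\to\CC P^1$ with fiber $X$ by the gluing
\begin{equation} \label{glue}
(t,x)\sim(u,y),\qquad x=t^k\cdot y .
\end{equation}
Besides $T$, it carries the action of another group $\CC^{\times}$, which
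multiplies $t$ by a scalar and fixes $y$. Let $z$ be the equivariant parameter of
this group. The parameter of the action on the fiber is $\l+kz$ over $t=0$, and
$\l$ over $t=\infty$.

An equivariant divisor class $D$ defines a divisor class on $P_k$. We say that a
section has degree $\b$ if this class has degree $D\cdot\b$ on it for all $D$. A
{\em stable section} is a genus $0$ stable map of degree one over $\CC P^1$.
Thus it is a section with trees of bubbles attached in the fibers. Let
$M^k_{\b}$ be the space of stable sections of degree $\b$ with one marked point
over $0$ and one over $\infty$. The {\em shift operator} is
\[ S_k(\l)\,a=\sum_{\b}Q^{\b}\,(\ev_{\infty})_*\big(\ev_0^*a\cap[M^k_{\b}]\big), \]
where the push-forward is defined by localization. In a basis of $H^*_T(X)$ it
is a square matrix. Let $\p_DQ^{\b}=(D\cdot\b)Q^{\b}$. We use two standard
identities (see \cite{BMO}, \cite[Chapter 8]{MO} and \cite[Section 3]{Ir}):
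\begin{equation} \label{inter}
z\,\p_DS_k(\l)+(D\bullet_{\l})\circ S_k(\l)=S_k(\l)\circ(D\bullet_{\l+kz}),
\end{equation}
\begin{equation} \label{inv}
S_k(\l)\circ S_{-k}(\l+kz)=1 .
\end{equation}

For $k>0$, both factors in (\ref{inv}) are regular at $\l=0$. To see this for the
first one, note that a $\CC^{\times}$-invariant section has $y$ constant. Hence
$\ev_{\infty}$ is proper on the $\CC^{\times}$-fixed locus, and only localization
with respect to $\CC^{\times}$ is needed. For the second one, a function of weight
$w>0$ on $X$ restricts to a section of $\calo(-kw)$ along any section of
$P_{-k}$, and so vanishes there. Hence $M^{-k}_{\b}$ is compact, and no
localization is needed at all.

\bigskip

\nin {\bf 3. Termination and rationality.}

\medskip

{\bf Theorem 1.} {\em For every conical symplectic resolution and every $k>0$,
the operator $S_k(0)$ is a Laurent polynomial in $Q$.}

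\medskip

{\bf Corollary 1.} {\em Quantum multiplication by any divisor class on a conical
symplectic resolution is a rational function of $Q$. Namely, with $S=S_1(0)$,}
\begin{equation} \label{gauge}
D\bullet_{z}\ =\ S^{-1}\,(z\,\p_DS+D\circ S).
\end{equation}

{\em Proof.} By (\ref{prod}), $D\bullet_0$ is the ordinary cup-product with $D$.
By (\ref{inv}), $\det S\neq0$. So (\ref{gauge}) is the case $k=1$, $\l=0$ of
(\ref{inter}). Since $z$ is an indeterminate, nothing is lost by substituting it
for $\l$.

\medskip

{\em Remarks.} (1) For $X=T^*\CC P^n$ the vector $S_k(0)1$ is the sum in (\ref{J})
at $\l=kz$, up to an invertible factor independent of $Q$.

(2) No mirror map intervenes in Corollary $1$. Since the $L_{\b}$ act through
$\A$, the corollary also holds equivariantly for any larger torus whose action
rescales the symplectic form.

\bigskip

\nin {\bf 4. Proof of Theorem 1.} Apply the gluing (\ref{glue}) to $Y$ instead of
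$X$, and impose the equations
\[ p(y)=c,\qquad p(x)=c\,t^{k\ell}. \]
We get a $\CC^{\times}$-equivariant family, with parameter $c$, of smooth
fibrations over $\CC P^1$. The member with $c=0$ is $P_k$. The fiber over $t=0$ is
always $X$, and the fiber over $t=\infty$ is $Y_c$. Fix $a\in H^*(X)[z]$. The
formula for the $Q^{\b}$-coefficient of $S_k(0)a$ makes sense for the whole family.
It gives a class in $H^*(Y)[z^{\pm1}]$ whose restriction to $Y_c$ is the class given
by the corresponding member. By (c), we may therefore compute at $c=1$.

Let $P\to\CC P^1$ be the member with $c=1$, and put $V=Y_1$. Over $t\neq0$ the
fibration $P$ is the product with the smooth {\em affine} variety $V$. So bubbles
occur only over $t=0$. The same construction with $\bar Y$ in place of $Y$ gives a
projective morphism $\Pi:P\to\bar P$, which is $\pi$ over $t=0$ and an isomorphism
elsewhere. The determinant of the vertical tangent bundle of $P$ is the pull-back
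of $\calo(k\ell n)$. Thus stable sections of every degree have virtual dimension
$2n+k\ell n$.

Let $\Gamma$ be the space of sections of $\bar P$. Its $\CC^{\times}$-fixed locus is
$V$, embedded as the sections with $y$ constant. Choose a relatively compact open
set $V'\subset V$ such that $H^*(V)\to H^*(V')$ is injective. The sections of $P$
may be obstructed. The following lemma, proved in Appendix $1$, removes the
obstructions near $V'$.

\medskip

{\bf Lemma.} {\em The restriction of $\Pi$ over a neighborhood of the constant
sections through $V'$ has an $S^1$-equivariant holomorphic deformation
$\Pi_s:P_s\to\bar P_s$ over $\CC P^1$, with $s$ in a polydisc $B$. The deformation is
trivial near $t=0$. Over $t\neq0$ the map $\Pi_s$ is an isomorphism, and the fibers
are open subsets of $V$. In the space of pairs $(s,\text{section of }\bar P_s)$ there
is an invariant open set $\tilde\Gamma\supset\{0\}\times V'$ with the following
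properties.

Let $H$ be the space of pairs $(s,\text{section of }P_s)$ lying over
$\tilde\Gamma$. Then

{\rm (i)} the sections in $H$ have only finitely many degrees;

{\rm (ii)} $H$ is a manifold of dimension $\delta=\dim B+2n+k\ell n$, and
evaluation at $t=0$ is a submersion $H\to X$;

{\rm (iii)} the space of pairs $(s,\text{stable section of }P_s)$ of any given
degree lying over $\tilde\Gamma$ is proper over $\tilde\Gamma$.}

\medskip

Let $\b$ be different from the degrees in (i). We show that the
$Q^{\b}$-coefficient vanishes.

Let $\tilde M$ be the space of stable sections of degree $\b$ over $\tilde\Gamma$,
with one marked point which is free to move over $\CC P^1$. Its virtual dimension
is $\delta+1$. Write $\tilde P$ for the total space of the family $P_s$, and
consider the proper map
\[ F:\tilde M\to\tilde\Gamma\times_B\tilde P \]
which records the section of $\bar P_s$ and the image of the marked point.

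{\em The image of $F$ has dimension at most $\delta$.} Indeed, a point of the image
is determined by the main component $\gamma\in H$ and the image of the marked point.
There are two cases.

Suppose that the marked point lies over $t\neq0$, and hence on $\gamma$. By the
choice of $\b$, the stable section has a bubble. So $\gamma(0)$ lies in the
exceptional locus of $\pi$. By (ii), such $\gamma$ form a set of dimension at most
$\delta-1$, and the marked point adds one dimension.

Suppose that the marked point lies over $t=0$. Then its image $x$ satisfies
$\pi(x)=\pi(\gamma(0))$. The pairs $(\gamma,x)$ with this property form the space
$H\times_XZ$. By (ii) and (a), its dimension is $(\delta-2n)+2n=\delta$.

It follows that $F_*[\tilde M]=0$. Here virtual classes are taken in the analytic
category (see \cite{BF} and \cite[Section 2]{Pa}). The vanishing also holds
$S^1$-equivariantly. Indeed, the circle action extends to a local holomorphic
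action of $\CC^{\times}$, so the mixed spaces $S^{2m+1}\times_{S^1}(\cdot)$ are
analytic over $\CC P^m$. The same count applies to them, with all dimensions raised
by $m$.

Take the Gysin restriction to $s=0$ and $t=0$, multiply by $a$, and push forward
to $\Gamma$. (The last step is legitimate because the class vanishes already on the
image of $F$, which is proper over $\tilde\Gamma$.) We find that the push-forward of
$\ev_0^*a\cap[M^k_{\b}]$ to $\Gamma$ vanishes on an invariant neighborhood of $V'$.
By the localization theorem, this push-forward comes from a unique class in
$H^*(V)[z^{\pm1}]$, and that class is the $Q^{\b}$-coefficient we are computing.
Localization commutes with restriction to invariant open sets. So the coefficient
vanishes on $V'$, and hence on $V$. The finite set of excluded degrees does not
depend on $a$, and Theorem $1$ follows.

\bigskip

\nin {\bf 5. Multiple covers.} Let $\mu$ be the M\"obius function, and put
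\[ N_{\b}=\sum_{m|\b}\frac{\mu(m)}{m}\,L_{\b/m}. \]
With this definition, (\ref{conj}) is an identity of formal series. The
conjecture says that only finitely many $N_{\b}$ are non-zero as operators.

Let $A$ be a torus, possibly trivial, which acts on $X$, commutes with $T$ and
preserves the symplectic form. It acts on $Y$ and preserves $p$.

\medskip

{\bf Proposition.} {\em {\rm (i)} The cycles $N_{\b}$ are integral.

{\rm (ii)} Let $D$ be the first Chern class of an $A$-equivariant ample line bundle.
Then the operators $[D,N_{\b}]/(D\cdot\b)$ on $H^*_A(X)$ lie in one finitely
generated abelian group.}

\medskip

The proof is given in Appendix $2$.

\bigskip

\nin {\bf 6. The poles.}

\medskip

{\bf Theorem 2.} {\em For every conical symplectic resolution,
\begin{equation} \label{poles}
D\bullet_{\l}\ =\ D+\h\sum_{\a,\,a}(D\cdot\a)\,\frac{aQ^{\a}}{1-aQ^{\a}}\,R_{\a,a}.
\end{equation}
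The sum is finite, the classes $\a$ are primitive, and the $a$ are non-zero
algebraic numbers. Moreover,

{\rm (i)} $R_{\a,a}$ lies in $\A$ and does not change when $a$ is replaced by a Galois
conjugate;

{\rm (ii)} $-\ell R_{\a,a}$ is diagonalizable, and its eigenvalues are non-negative
integers;

{\rm (iii)} if $a$ is not a root of unity, then $R_{\a,a}$ commutes with
multiplication by $H^2_A(X)$.}

\medskip

{\bf Corollary 2.} {\em Suppose that $H^*(X)$ is generated by $H^2(X)$, or that some
torus $A$ as above has finitely many fixed points on $X$. Then every $a$ with
$R_{\a,a}\neq0$ is a root of unity, and the sum in {\rm (\ref{conj})} is finite.}

\medskip

{\em Proof.} Let $R=R_{\a,a}$, where $a$ is not a root of unity. By (\ref{poles}),
$R$ is a linear combination of the $L_{\b}$, so $R1=0$. In the first case (iii) gives
$R=0$ immediately.

In the second case, write $R$ in the basis of $A$-fixed points, and fix $D$ as in the
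Proposition. By (iii), the entry of $R$ at a pair of fixed points $x\neq x'$
vanishes if $D|_x\neq D|_{x'}$.

If $D|_x=D|_{x'}$, this entry vanishes already for each $L_{\b}$. This is the broken
curve argument of \cite{OP1}. In an $A$-fixed stable map joining $x$ to $x'$, consider
the non-constant components $C_i$ on the path between the marked points. Let
$w_i\neq0$ be the tangent weight at the point where the path enters $C_i$. Then
\[ \textstyle\sum_i(D\cdot C_i)\,w_i=D|_x-D|_{x'}=0, \]
so the $w_i$ are not all equal. Hence some node with non-zero smoothing weight
separates two non-constant parts of the curve. The virtual class of such a fixed
locus vanishes by the gluing argument $(*)$ of Appendix $2$, with $Y^A$ in place
of $Y$.

Thus $R$ is diagonal, and $R1=0$ gives $R=0$.

Finally, let $R_m$ be the common value of $R_{\a,a}$ at the primitive $m$-th roots of
unity. The sum of the $d$-th powers of these roots is
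$\sum_{j|\gcd(m,d)}j\,\mu(m/j)$. Therefore
$N_{j\a}=\sum_{m\in j\ZZ}\mu(m/j)R_m$, which is zero for large $j$.

\bigskip

\nin {\bf 7. Proof of Theorem 2.} The arithmetic below follows the ideas of Minton
\cite{Mi} on Gauss congruences and of M\"uller \cite{Mu} on rational $2$-functions.

Fix one of the finitely many classes $\a$, and put
\begin{equation} \label{u}
u_d=d\,L_{d\a}=\sum_{j|d}j\,N_{j\a}\ \in\A .
\end{equation}
For each of the other classes $\a'$ choose $D'$ with $D'\cdot\a'=0$ and
$D'\cdot\a\neq0$. Apply all the derivations $\p_{D'}$ to (\ref{prod}). By
Corollary $1$, the series $\sum d^Nu_dx^d$ is rational for some $N$. So for large $d$
\[ u_d=\sum_aR_a(d)\,a^d . \]
Here $a$ runs over a finite Galois-stable set of non-zero elements of a Galois number
field $K$, and the $R_a$ are Laurent polynomials with coefficients in $\A\otimes K$.
By (\ref{u}) and part (i) of the Proposition, the $u_d$ lie in a lattice, and
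$u_{qe}\equiv u_e$ modulo $q$ for every prime $q$ and every $e\geq1$.

Fix $e\geq 1$. Let $q$ be a large prime which splits completely in $K$, and work modulo
a prime over $q$, so that $a^q\equiv a$. Suppose that the lowest power of $d$ in the
$R_a$ is $d^{-j}$ with $j>0$, and let $R_{a,-j}$ be its coefficients. Then
\[ 0\equiv(qe)^ju_{qe}\equiv\textstyle\sum_aR_{a,-j}\,a^e . \]
This holds for infinitely many $q$, so the sum is zero. Since $e$ is arbitrary, all
$R_{a,-j}$ vanish, which is a contradiction. Thus the $R_a$ are polynomials. Now
$u_e\equiv u_{qe}\equiv\sum R_a(0)a^e$ for infinitely many $q$, and so
\[ u_e=\textstyle\sum_aR_{\a,a}\,a^e\quad\text{for all }e\geq1,
\qquad R_{\a,a}:=R_a(0). \]
This is (\ref{poles}).

Next take primes with a given Frobenius element $\sigma$; there are infinitely many
by Chebotarev's theorem. The same congruence gives
$u_e=\sum R_{\a,a}\,\sigma(a)^e$, that is, $R_{\a,\sigma(a)}=R_{\a,a}$. Since the $u_e$
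are defined over $\QQ$, we also have $\sigma(R_{\a,a})=R_{\a,\sigma(a)}$. This
proves (i).

For (iii), it is enough to take $D$ ample. Choose a large split prime $q$ and embed
$K$ in $\QQ_q$. The numbers $a$ are then units, with distinct Teichm\"uller
representatives $[a]$. By (\ref{u}) and part (ii) of the Proposition,
\[ [D,\,u_{q^re}-u_{q^{r-1}e}]=O(q^{2r})\qquad(1\leq e<q). \]
On the other hand,
\[ a^{q^re}-a^{q^{r-1}e}=q^{r-1}(q-1)\,e\,[a]^e\log_qa+O(q^{2r}), \]
where $\log_q$ is the $q$-adic logarithm. Divide by $q^{r-1}$ and let $r\to\infty$. We
obtain
\[ \textstyle\sum_a[a]^e\,\log_q(a)\,[D,R_{\a,a}]=0\qquad(1\leq e<q). \]
By Vandermonde's determinant, each summand vanishes. A $q$-adic unit with zero
logarithm is a root of unity, and (iii) follows.

For (ii), put $z=1$ and $\Psi=Q^{\mathbf D}S$. Here
$Q^{\mathbf D}=\exp\sum D_i\ln Q_i$ for a basis $D_i$ of $H^2(X)$. Then (\ref{gauge})
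reads $\p_D\Psi=\Psi\circ(D\bullet_1)$. Restrict this system to a disc transverse to
the divisor $aQ^{\a}=1$ at a general point. By (\ref{poles}), it has a simple pole with
residue $-\ell R_{\a,a}$. By Theorem $1$, it has the holomorphic fundamental matrix
$\Psi$. For a system with a simple pole, the eigenvalues of the residue are leading
exponents of solutions, and a non-trivial Jordan block produces a logarithm. This
proves (ii).

\bigskip

\nin {\bf 8. Further comments.}

{\em On roots of unity.} We have not proved (\ref{conj}) for every $X$. By
Theorem $2$, it can fail only through a pole away from the roots of unity whose
residue commutes with all divisors. The congruence in the Proposition does not detect
such a residue.

\medskip

{\em On quantum Riemann -- Roch.} Localization expresses $S_k$ through two fundamental
solutions of the quantum connection and one factor independent of $Q$. That factor is
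the ratio, at $\l+kz$ and $\l$, of the gamma functions which \cite{CG} attaches to the
normal bundle of $X^T$. So (\ref{inter}) is a geometric version of the integration by
parts in Section $8$ of \cite{CG}. There it produces a hypergeometric series from
a known J-function. Here it recovers an unknown connection from a finite sum.

\medskip

{\em On K-theory.} We showed that the unwanted virtual cycles have images of too small
a dimension. This says nothing about the vanishing of the corresponding sheaves.
Rationality of the quantum difference equation of a general symplectic resolution
would need a further argument. The same is true of the quantum product by classes
outside the subring generated by divisors.

\section*{Appendix 1. The proof of the Lemma}

Since $V$ is affine, there are algebraic vector fields $\xi_1,\dots,\xi_r$ which span
all its tangent spaces. Regard them as vertical vector fields on $P$ over $t\neq0$.
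Choose $N$ such that all $t^N\xi_i$ are regular along the fiber over $t=0$.

Let $V''$ be a relatively compact open neighborhood of the closure of $V'$. For small
$v\in\CC^r$, the composition of flows
\[ \phi_v=\exp(v_1\xi_1)\circ\dots\circ\exp(v_r\xi_r) \]
is an open embedding of $V''$ in $V$. For $s=(s_{ij})$ in a small polydisc
$B\subset\CC^{rN}$, put $v_i(t)=\sum_{j=1}^Ns_{ij}t^j$. Consider the open subsets
\[ P^{in}=P|_{|t|<1/2}\ \cup\ \big(\{1/4<|t|<2\}\times V''\big),\qquad
P^{out}=\{|u|<1\}\times V \]
of $P$, where the products are written in the coordinate $y$. Define $P_s$ by gluing
them over $1<|t|<2$ by the map
\[ (t,y)\mapsto(1/t,\ \phi_{v(t)}(y)). \]
The graph of this map is closed in $P^{in}\times P^{out}$, so $P_s$ is Hausdorff. The
same gluing defines $\bar P_s$ and $\Pi_s$. The circle acts on the family if $s_{ij}$ is
given the weight $-j$. By the Mayer -- Vietoris sequence, the total space has the same
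ordinary homology as the member $s=0$, which is open in $P$. Thus the degrees of stable
sections are defined and are locally constant.

The pairs $(s,\text{section of }\bar P_s)$ form an open subset of a relative Douady
space. Each such section lifts uniquely to $P_s$, because $\Pi_s$ is proper and is an
isomorphism over $t\neq0$. We take for $\tilde\Gamma$ a sufficiently small, relatively
compact, invariant neighborhood of the closure of $\{0\}\times V'$.

\medskip

{\em Property {\rm (iii)}.} Pull back the maps $\Pi_s$ along the universal section. We
get a proper map $E\to\tilde\Gamma\times\CC P^1$ which is an isomorphism over $t\neq0$.
Over $|t|<1/2$ it has a relatively ample line bundle. Locally on $\tilde\Gamma$ this
bundle is trivial on an annulus, and so it extends over $\CC P^1$. Hence $E$ is locally
projective over $\tilde\Gamma$. The stable sections in (iii) are exactly the stable
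sections of this family, and those of a given degree form a proper space over
$\tilde\Gamma$.

\medskip

{\em Property {\rm (i)}.} Let $W$ be an irreducible analytic subset of the space of
sections of the $\bar P_s$. Over $W\times\CC P^1$, the space $E$ has one component which
dominates the base. Its part over $t=0$ has dimension $\dim W$, and so is finite over a
dense Zariski-open subset $W^{\circ}$ of the smooth locus of $W$. A finite bimeromorphic
map onto a manifold is an isomorphism. So the lifts vary holomorphically over the
connected set $W^{\circ}$ and have a single degree there. The set $W-W^{\circ}$ is
analytic and has smaller dimension, and only finitely many of its components meet the
compact closure of $\tilde\Gamma$. Induction on $\dim W$ proves (i).

\medskip

{\em Property {\rm (ii)}.} Let $\gamma$ be a section of $P_s$, and let ${\mathcal T}$ be
the pull-back of the vertical tangent bundle along $\gamma$. By deformation theory, it
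suffices to show that the Kodaira -- Spencer map
\[ T_sB\to H^1\big(\CC P^1,\ {\mathcal T}(-[0])\big) \]
is surjective. The target is the space of H\"older sections of ${\mathcal T}$ on the
circle $|t|=3/2$, modulo those which extend holomorphically to the outside, and modulo
those which extend holomorphically to the inside and vanish at $0$.

Split an $r$-tuple of H\"older functions on the circle as
\[ f_i=f_i^{-}+\textstyle\sum_{j=1}^Nf_{ij}t^j+f_i^{+}, \]
where $f_i^-$ contains the powers $t^j$ with $j\leq0$, and $f_i^+$ those with $j>N$. In
the chart $P^{in}$, send this tuple to the section
\begin{equation} \label{op}
\sum_if_i^{-}\,\phi_v^*\xi_i\ +\ \sum_{i,j}f_{ij}t^j\,(d\phi_v)^{-1}
\frac{\p\phi_v}{\p v_i}\ +\ \sum_if_i^{+}\,\xi_i
\end{equation}
of ${\mathcal T}$, where $v=v(t)$. The first sum extends to the outside. The second
represents a Kodaira -- Spencer class. The third extends to the inside and vanishes at
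$0$ by the choice of $N$, {\em whatever the behavior of $\gamma$ at $t=0$}. So it is
enough that the operator (\ref{op}) be surjective.

At $s=0$ this operator is $(f_i)\mapsto\sum f_i\xi_i$, which is surjective. It depends
continuously on $s$ and on the restriction of $\gamma$ to the circle, and hence on the
point of $\tilde\Gamma$. Surjectivity is an open condition for bounded operators between
Banach spaces. So it holds on all of $\tilde\Gamma$ if $\tilde\Gamma$ is small enough.

\section*{Appendix 2. The proof of the Proposition}

We first take $A$ trivial. We use the following observation repeatedly.

\smallskip

$(*)$ {\em A space obtained by gluing, at a node, two spaces of non-constant stable maps
to $Y$ has zero virtual class.}

\smallskip

\nin Indeed, the class is the Gysin pull-back, along the diagonal of $Y$, of a class
supported over $X\times X$. The excess bundle is the normal bundle of $X$ in $Y$, which is
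trivial.

Let $M=Y_{0,2,\b}$. The reduced stack of $M$ maps properly to $Z$ by
$\ev=\ev_1\times\ev_2$. Let $\tau:G_0(Z)\to H_*(Z)$ be the Riemann -- Roch transformation.
It factors through topological K-homology \cite{BFM}, so its image is finitely generated.
Its component of complex dimension $2n$ takes values in integral cycles. For a vector
bundle $W$ on $M$, the virtual Kawasaki -- Riemann -- Roch formula \cite{Toe, To, RS} reads
\begin{equation} \label{kaw}
\tau\big(\ev_*(W\otimes\calo^{vir})\big)=\sum_I\ev_*\left(
\frac{\ch(\Tr W)\,\Td({\mathcal T}_I)}{\ch(\Tr\Lambda_{-1}{\mathcal N}_I^*)}\cap[I]\right).
\end{equation}
Here $I$ runs over the components of the inertia stack, whose points are stable maps
$f:C\to Y$ with an automorphism $g$. The classes ${\mathcal T}_I$ and ${\mathcal N}_I$ are
the fixed and moving parts of the virtual tangent bundle.

The components $I$ are described in \cite{GT}. Call a node {\em unbalanced} if its
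stabilizer in $\langle g\rangle$ acts non-trivially on its smoothing line. Such a node
persists on $I$, and $[I]$ is obtained by gluing at its image in $C/\langle g\rangle$. If
both sides are non-constant, then $[I]=0$ by $(*)$. If one side is constant, then by
stability it contains both marked points, and $\ev(I)$ lies in the diagonal $\Delta$ of the
exceptional locus of $\pi$. Note that $\dim\Delta<2n$. We compute modulo classes supported
on $\Delta$.

Suppose that there are no unbalanced nodes, and let $m$ be the order of $g$. Then
$C\to C/\langle g\rangle$ is the cyclic cover totally ramified at the two marked points.
So $m$ divides $\b$, and $I$ maps to $Y_{0,2,\b/m}$, taking $[I]$ to
$m^{-1}[Y_{0,2,\b/m}]$. There is one copy of this locus for each primitive $m$-th root of
unity $\zeta$. On it, the cotangent lines ${\mathcal L}_1,{\mathcal L}_2$ at the marked
points satisfy
\[ \ch\Tr{\mathcal L}_1=\zeta e^{\psi_1/m},\qquad
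\ch\Tr{\mathcal L}_2=\zeta^{-1}e^{\psi_2/m}, \]
where the $\psi_i$ are pulled back from $Y_{0,2,\b/m}$.

By $(*)$ and stability again, the intersection of $[I]$ with any boundary divisor is zero
or is supported over $\Delta$. Consider two line bundles defined on the smooth stack of
such covers equipped with vector bundles on the quotient curve. If they agree on the open
part where $C$ is irreducible, then they differ by boundary divisors. We may therefore
compare ranks and first Chern classes under the assumption that $C$ is irreducible.

In that case the direct image of $\calo_C$ is the sum of $\calo$ and $m-1$ line bundles of
degree $-1$. So each of the $m-1$ eigenspaces of ${\mathcal N}_I$ is the complex
\[ R\Gamma\big(C/\langle g\rangle,\ T_Y\otimes\calo(-x_1)\big) \]
tensored with a line bundle from the base. Here $x_1$ is the first marked point. This
complex has rank zero, because $c_1(Y)=0$. So all the eigenspaces have rank zero and the
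same first Chern class. Consequently
\[ \frac{\Td({\mathcal T}_I)}{\ch(\Tr\Lambda_{-1}{\mathcal N}_I^*)}=1+\theta_m+\dots, \]
where the divisor class $\theta_m$ does not depend on $\zeta$, and the dots stand for terms
of higher degree. In the same way we obtain the divisor relations of \cite{LP} on
$Y_{0,2,\b/m}$:
\[ \psi_1=-\psi_2=\frac{m}{D\cdot\b}\,(D_2-D_1),\qquad D_i=\ev_i^*D . \]

Recall that the primitive $m$-th roots of unity add up to $\mu(m)$. Take
$W={\mathcal L}_1$. The component of (\ref{kaw}) of dimension $2n$ is
$\sum_m\mu(m)m^{-1}L_{\b/m}=N_{\b}$. This proves (i).

Now take $W={\mathcal L}_1-{\mathcal L}_2$. The terms with $\theta_m$ cancel in the sum
over $\zeta$. The component of (\ref{kaw}) of dimension $2n-1$ is therefore
\begin{equation} \label{sub}
\sum_{m|\b}\frac{\mu(m)}{m^2}\,\ev_*\big((\psi_1-\psi_2)\cap[Y_{0,2,\b/m}]\big)
=\frac{2}{D\cdot\b}\,(D_2-D_1)\cap N_{\b},
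\end{equation}
plus a class supported on $\Delta$. Transposition of the two factors of $Z$ changes the
sign of both (\ref{kaw}) and (\ref{sub}), and it fixes every class supported on $\Delta$.
So the extra class is zero. Thus all the classes (\ref{sub}) lie in one finitely generated
group. As an operator, (\ref{sub}) is $\pm2[D,N_{\b}]/(D\cdot\b)$. This proves (ii).

For a general torus $A$, apply the same argument to the mixed space of $Y$ over a product
of projective spaces which approximates $BA$. The observation $(*)$ remains true because
$p$ is $A$-invariant. The Todd class of the base does not affect (\ref{sub}), since the
top-dimensional component vanishes for $W={\mathcal L}_1-{\mathcal L}_2$.

\end{document}
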